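\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsfonts,amsmath,amssymb,amsthm}

\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\Z{{\mathbb Z}}
\newcommand\E{{\mathbb E}}
\newcommand\cT{{\mathcal T}}
\newcommand\cG{{\mathcal G}}
\newcommand\fg{{\mathfrak g}}
\newcommand\fa{{\mathfrak a}}
\newcommand\sys{\operatorname{sys}}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\newcommand\Ad{\operatorname{Ad}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Nilflows without mixing time-changes]{Diophantine nilflows without mixing time-changes, and mixing time-changes with singular spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
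Non-trivial smooth time-changes of Diophantine nilflows have been expected to mix at a polynomial rate and to have Lebesgue spectrum. We show that each part of this picture can fail. In every step $k\geq 2$ there are Diophantine nilflows for which every smooth function of zero average is a measurable coboundary, so that no smooth time-change is even weakly mixing. On the five dimensional Heisenberg nilmanifold the frequency can be of bounded type. For Diophantine Heisenberg nilflows of any dimension we give a necessary and sufficient condition for a mixing smooth time-change to exist. Finally, we construct a nilflow of bounded type whose analytic time-changes are all measurably trivial, whose generic smooth time-change has purely singular spectrum, and which has mixing time-changes with purely singular spectrum and arbitrarily slow decay of correlations.
\end{abstract}
\maketitle

\section{Introduction}

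This paper is about the extent to which a smooth change of speed can make a nilflow chaotic. A nilflow is never weakly mixing, because it has a linear toral flow as a factor. On the other hand, when the nilmanifold is not a torus there are infinitely many obstructions to solving the cohomological equation in smooth functions \cite{FF2}, so that very few time-changes are smoothly trivial. The accepted picture is that the others destroy the toral factor and, when the frequency is Diophantine, behave like time-changes of horocycle flows, which mix polynomially and have countable Lebesgue spectrum \cite{FU}, \cite{FFK}.

The evidence comes mostly from dimension three. A.~Avila, G.~Forni and C.~Ulcigrai \cite{AFU} proved that, for any ergodic flow on a three dimensional Heisenberg nilmanifold, the time-changes in a dense class are mixing unless they are smoothly trivial. They asked whether this extends to step two with more generators and to higher step (Questions b and c of their paper). They conjectured polynomial decay for Diophantine frequencies, and countable Lebesgue spectrum. They also proposed a general principle: a uniquely ergodic smooth flow which equidistributes at polynomial speed should have a polynomially mixing smooth time-change. Forni and A.~Kanigowski \cite{FK} proved polynomial decay in dimension three, for frequencies of bounded type and a generic class of time-changes. They stated the expectation that non-trivial time-changes of nilflows mix polynomially in general, and left open the absolute continuity of the spectrum.

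After work of D.~Ravotti \cite{Ra} on filiform nilflows, Avila, Forni, Ravotti and Ulcigrai \cite{AFRU} proved, for every ergodic non-toral nilflow, that the time-changes in a dense class are mixing unless they are \emph{measurably} trivial. Their theorem does not say which alternative occurs. Their Problem~2 asks for a description of the measurably trivial time-changes, and their Problem~3 for rates of mixing under a Diophantine condition.

\smallskip
We prove that the mixing alternative can be empty. In every step there are Diophantine nilflows \emph{all} of whose smooth time-changes are measurably trivial, and in dimension five there are such nilflows of bounded type (Theorem~\ref{mainthm1}). This answers Questions b and c of \cite{AFU} in the negative. Since Diophantine nilflows equidistribute at polynomial speed \cite{GT}, it also disproves the principle recalled above. It shows as well that Katok's conjecture \cite{Ka}, according to which only Diophantine linear flows are cohomology free, becomes false if measurable transfer functions are allowed. On Heisenberg nilmanifolds of any dimension we determine exactly which flows have this property (Theorem~\ref{mainthm2}).

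The conjectured picture is not restored by assuming that the time-change is mixing. For another nilflow of bounded type we obtain mixing time-changes with purely singular spectrum and with correlations decaying as slowly as we please (Theorem~\ref{mainthm3}). Thus the bounded type theorem of \cite{FK} has no analogue for frequencies of bounded type in dimension five. Smooth mixing flows with singular spectrum were first constructed by B.~Fayad \cite{Fa}, from Liouville linear flows. In our examples the frequency is as far from Liouville as possible, and the time-change destroys the Lebesgue component which the nilflow already has.

Our frequencies form a set of measure zero, and the mechanism is not available in dimension three. The results therefore say nothing against the conjectures in dimension three, or for almost every frequency. They show that no classical Diophantine condition can be the right hypothesis.

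\smallskip
The right hypothesis concerns renormalization. In dimension three the renormalization orbit of a nilflow \cite{FF1} is the geodesic which encodes the continued fraction of its frequency. In higher dimension it is an orbit in a space of symplectic lattices (see \cite{CF}), and it is no longer the orbit which encodes Diophantine approximation. We show that the first can escape to infinity at linear speed while the second stays bounded. Escape is produced by a relay of short vectors, as in the singular systems of Khintchine \cite{Kh} and the divergent trajectories of Dani \cite{Da}. It is known that theta sums concentrate on thin sets when the renormalization orbit is in the cusp (see \cite{GM}). If it never comes back, smoothed ergodic integrals are negligible at almost every point and at all large scales, although their $L^2$ norm grows like $T^{1/2}$. Summing them solves the cohomological equation.

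Singular spectrum appears when the escape is slightly slower than linear. A measurably trivial time-change commutes with a measurable circle action, and so each vector has a spectral measure on $\R\times\Z$, which is atomic on $\R\times\{0\}$. We find arbitrarily small perturbations which move the $\Z$ coordinate by one step of a fixed random walk. The steps have tails no heavier than those of the Cauchy law, which is just enough for recurrence. In this way all the spectral mass is eventually caught on a set of small Lebesgue measure.

\medskip
\paragraph{\it Outline of the paper.} Section~\ref{sec:def} contains the definitions and the three main theorems. In Section~\ref{sec:short} we solve the cohomological equation in the presence of short vectors. The frequencies of bounded type are constructed in Section~\ref{sec:bounded} and the examples of higher step in Section~\ref{sec:higher}. Sections~\ref{sec:lower} and~\ref{sec:stretch} give the converse: lower bounds for ergodic integrals, and then mixing. In Section~\ref{sec:limit} we construct the perturbations which drive the random walk, and in Section~\ref{sec:spec} we analyze the spectral measures.

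\section{Definitions}\label{sec:def}

\subsection{Nilflows and time-changes}
Let $M=\Gamma\backslash G$ be a compact nilmanifold, with Lie algebra $\fg$ and Haar probability measure $\mu$. An element $X\in\fg$ generates the nilflow $\phi_t(x)=x\exp(tX)$. Its \emph{frequency} is the image $\bar X$ of $X$ in $\fg/[\fg,\fg]\cong\R^d$, where $\Gamma$ projects onto $\Z^d$. The flow is ergodic, and then uniquely ergodic, if and only if $\ell(\bar X)\neq0$ for all non-zero integer linear forms $\ell$. It is \emph{Diophantine} if $|\ell(\bar X)|\geq c|\ell|^{-\nu}$ for some $c,\nu>0$, and of \emph{bounded type} if this holds with the smallest possible exponent $\nu=d-1$.

Put $S_Tf=\int_0^Tf\circ\phi_t\,dt$. We call $f$ a \emph{measurable coboundary} if there is a measurable \emph{transfer function} $u$ such that $S_tf=u\circ\phi_t-u$ almost everywhere, for each $t$. By Fourier series, on the toral factor of a Diophantine nilflow every smooth function of zero average has a smooth transfer function.

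Let $\cT$ be the set of positive smooth functions of average $1$, with the $C^\infty$ topology. For $\tau\in\cT$ the \emph{time-change} $h^\tau$ is the flow of $X/\tau$. It preserves $\tau\mu$. It is \emph{measurably trivial} if $\tau-1$ has a measurable transfer function $u$. In this case
\begin{equation}\label{eq:conj}
x\mapsto\phi_{u(x)}(x)
\end{equation}
is an isomorphism from $(h^\tau,\tau\mu)$ to $(\phi,\mu)$, see \cite{Ka}. A property is \emph{generic} if it holds on a residual set.

We write $e(z)=e^{2\pi iz}$, and $\|f\|_{C^r}$ for the supremum of $|W_1\cdots W_if|$ over $i\leq r$ and unit vectors $W_1,\dots,W_i\in\fg$. For $B\geq1$ let $\cG(B)$ be the Gevrey class of functions with $\|f\|_{C^r}\leq B(Br^2)^r$ for all $r\geq0$. Every real analytic function belongs to some $\cG(B)$.

\subsection{Heisenberg nilmanifolds}
Let $\omega$ be the standard symplectic form on $\R^{2g}$. The Heisenberg group is $\R^{2g}\times\R$ with the product
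$$(v,z)(v',z')=(v+v',z+z'+\tfrac12\omega(v,v')).$$
We write $(v,z)=\exp(v+zZ)$, so that $[v,v']=\omega(v,v')Z$. The lattice $\Gamma$ is generated by the exponentials of the standard basis of $\R^{2g}$. It projects onto $\Z^{2g}$ and meets the center in $\exp(\Z Z)$. A right translation removes the central component of the generator of an ergodic flow, so we take $X\in\R^{2g}$.

We have $L^2(M)=\bigoplus_{n\in\Z}H_n$, where $\exp(zZ)$ acts on $H_n$ by $e(nz)$. For $m\in\Z^{2g}$ choose $(m,z_m)\in\Gamma$ and define $\psi_m:M\to\R/\Z$ by $\psi_m(\Gamma(v,z))=\omega(v,m)-z_m$. The group law gives $x\exp m=x\exp(\psi_m(x)Z)$, hence
\begin{equation}\label{eq:hol}
f(x\exp m)=e(n\psi_m(x))f(x)\qquad\text{for }f\in H_n.
\end{equation}
If $m\neq0$ then $\psi_m$ is uniformly distributed.

For $v,W\in\R^{2g}$ we have $W[f(\cdot\exp v)]=(Wf-\omega(v,W)Zf)(\cdot\exp v)$. Integrating by parts along a unit vector $W$ with $\omega(v,W)=|v|$ gives, for smooth $f,f'\in H_n$ and $n\neq0$,
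\begin{equation}\label{eq:decay}
|\langle f(\cdot\exp v),f'\rangle|\leq C(1+|v|)^{-4}\|f\|_{C^4}\|f'\|_{C^4}.
\end{equation}
In particular the nilflow is mixing on $H_0^\perp$, and for compactly supported $b$,
\begin{equation}\label{eq:L2}
\Big\|\int b(t)\,f\circ\phi_t\,dt\Big\|_2\leq C\|b\|_{L^2(\R)}\|f\|_{C^4}.
\end{equation}
Constants may depend on $X$, except in Section~\ref{sec:bounded}. We single out the class of time-changes
$$\cT_1=\{1+\re f\;:\;f\in C^\infty(M)\cap H_1,\ |f|<1\}.$$

\subsection{Renormalization}
Fix $Y\in\R^{2g}$ with $\omega(X,Y)=1$ and a norm on the symplectic complement of $X$ and $Y$. Write $v=q(v)X+w(v)+y(v)Y$, with $w(v)$ in that complement. Then $y(v)=\omega(X,v)$ and
\begin{equation}\label{eq:omega}
\omega(v,v')=q(v)y(v')-y(v)q(v')+\omega(w(v),w(v')).
\end{equation}
Renormalization at time $T$ replaces $(X,Y)$ by $(TX,Y/T)$. The length of the shortest lattice vector in the new frame is
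$$\sys(T)=\min_{m\in\Z^{2g}\setminus\{0\}}\max\big(|q(m)|/T,\ |w(m)|,\ T|y(m)|\big).$$
For $T\geq1$, another choice of $Y$ or of the norm changes it by a bounded factor.

\begin{definition}
The nilflow \emph{collapses} if there is $a>0$ such that $\sys(T)\leq T^{-a}$ for all large $T$.
\end{definition}

\noindent\textbf{Main results.}

\begin{theorem}\label{mainthm1}
On the five dimensional Heisenberg nilmanifold there is a nilflow of bounded type for which every smooth function of zero average is a measurable coboundary. For every $k\geq2$ there is a Diophantine nilflow with the same property on a nilmanifold of step $k$. For these nilflows $h^\tau$ is measurably isomorphic to $\phi$ for every $\tau\in\cT$, and so no smooth time-change is weakly mixing.
\end{theorem}

\begin{theorem}\label{mainthm2}
Let $\phi$ be an ergodic Heisenberg nilflow, in any dimension.
\begin{itemize}
\item[(a)] If $\phi$ collapses, every smooth function in $H_0^\perp$ is a measurable coboundary.
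\item[(b)] If $\phi$ does not collapse, $h^\tau$ is mixing for generic $\tau\in\cT_1$.
\item[(c)] All smooth time-changes of $\phi$ are measurably trivial if and only if $\phi$ is Diophantine and collapses.
\end{itemize}
In particular, a Diophantine Heisenberg nilflow has a mixing smooth time-change if and only if it does not collapse.
\end{theorem}

\begin{theorem}\label{mainthm3}
On the five dimensional Heisenberg nilmanifold there is a nilflow of bounded type with the following properties.
\begin{itemize}
\item[(a)] Every real analytic time-change is measurably trivial.
\item[(b)] For generic $\tau\in\cT$, the flow $h^\tau$ is weakly mixing and has purely singular spectrum.
\item[(c)] For generic $\tau\in\cT_1$, the flow $h^\tau$ is mixing and has purely singular spectrum.
\item[(d)] Let $\varrho(t)>0$ decrease to $0$. For generic $\tau\in\cT_1$, and for generic $\tau\in\cT$, there are smooth functions of zero average whose correlation under $h^\tau_t$ is not $O(\varrho(t))$.
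\end{itemize}
\end{theorem}

\section{Short vectors and coboundaries}\label{sec:short}

Fix a smooth function $\Phi$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, with $|\Phi^{(i)}|\leq(Ci^2)^i$. Put $\varphi(t)=\Phi(t)-\Phi(2t)$ and
$$u_Tf=-\int_0^\infty\Phi(t/T)f\circ\phi_t\,dt,\qquad \Delta_Tf=u_{T/2}f-u_Tf=\int\varphi(t/T)f\circ\phi_t\,dt.$$
Then
\begin{equation}\label{eq:Xu}
Xu_Tf=f+\frac1T\int\Phi'(t/T)f\circ\phi_t\,dt.
\end{equation}
On any ergodic nilflow, if $f$ has zero average, the last term tends to $0$ uniformly. Therefore, \emph{if $\sum_j\Delta_{2^j}f$ converges almost everywhere, then $f$ is a measurable coboundary, with transfer function $\lim_ju_{2^j}f$}.

In the rest of this section $\phi$ is an ergodic Heisenberg nilflow.

\begin{lemma}\label{lemma:short}
Let $T\geq1$ and $\sys(T)\leq\epsilon\leq1$. Outside a set of measure at most $2\epsilon^{1/4}$ we have, for all smooth $f\in H_0^\perp$ and all $r\geq2$,
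$$|\Delta_Tf|\leq C^r\,T\,\epsilon^{(r-1)/4}N_r(f),\qquad\text{where }N_r(f)=\max_{i\leq r}r^{2(r-i)}\|f\|_{C^i}.$$
\end{lemma}

\begin{proof}
Let $m=qX+W$, with $W=w+yY$, be a lattice vector which realizes $\sys(T)$. Regard $m$ as a vector field on $M$. If $b$ is smooth and supported in $[1/2,2]$, the derivative of $\int b(t/T)F\circ\phi_t\,dt$ along $m$ is
$$\int\Big[-\frac qT\,b'(t/T)\,F+b(t/T)\,WF-Ty\cdot\frac tT\,b(t/T)\,ZF\Big]\circ\phi_t\,dt.$$
The numbers $|q|/T$, $|W|$ and $T|y|$ are at most $C\epsilon$. Let $f_n$ be the component of $f$ in $H_n$, and iterate the formula $r$ times, starting from $b=\varphi$ and $F=f_n$. We get $3^r$ terms. In a term with $i$ derivatives on $f_n$, the function $\varphi(s)$ has been differentiated $r-i$ times and multiplied at most $r$ times by $s$, so the weight is at most $C^rr^{2(r-i)}$. Thus the $r$-th derivative of $\Delta_Tf_n$ along $m$ is bounded by $T(C\epsilon)^rN_r(f)$. The same bound holds for its $r$-th difference under $x\mapsto x\exp m$. By \eqref{eq:hol} this says that
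$$|e(n\psi_m)-1|^r\,|\Delta_Tf_n|\leq T(C\epsilon)^rN_r(f).$$
Discard the set where $n\psi_m$ is within $\epsilon^{1/2}$ of $0$ for some $1\leq n\leq\epsilon^{-1/4}$, and sum over $0<|n|\leq\epsilon^{-1/4}$. For larger $|n|$ use $|f_n|\leq|n|^{-r}\|f\|_{C^r}$.
\end{proof}

\begin{corollary}\label{cor:collapse}
If $\phi$ collapses, every smooth $f\in H_0^\perp$ is a measurable coboundary.
\end{corollary}

\begin{proof}
Take $\epsilon=T^{-a}$ and a fixed $r\geq1+8/a$. By the Borel--Cantelli lemma, $\Delta_{2^j}f(x)=O(2^{-j})$ for almost every $x$.
\end{proof}

\begin{corollary}\label{cor:gevrey}
Let $T$ be large, $\sys(T)\leq\epsilon$ and $B\log T\leq\epsilon^{-1/20}$. If $f\in\cG(B)\cap H_0^\perp$, then $|\Delta_Tf|\leq1/T$ outside a set of measure at most $2\epsilon^{1/4}$.
\end{corollary}

\begin{proof}
Take $r=\lceil\log T\rceil$. The bound of the lemma is at most $TB\epsilon^{-1/4}(CBr^2\epsilon^{1/4})^r\leq T\epsilon^{r/10-1}$, and $\epsilon\leq(\log T)^{-20}$.
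\end{proof}

\section{Frequencies of bounded type}\label{sec:bounded}

Let $g=2$. Write vectors as $m=(q,p,s)\in\R\times\R^2\times\R$, with $\omega(m,m')=qs'-sq'+\det(p,p')$. For $X=(1,\alpha,c)$ take $Y=(0,0,1)$. Then $q(m)=q$, we can identify $w(m)$ with $p-q\alpha\in\R^2$, and the last term of \eqref{eq:omega} becomes $\det(w,w')$. The change of coordinates $m\mapsto(q,w,y)$ preserves volume. Since $\omega$ is unimodular, $X$ is of bounded type exactly when $|y(l)|\,|l|^3$ is bounded below on $\Z^4\setminus\{0\}$.

Let $a=10^{-4}$, let $Q_1$ be a large integer, and put $Q_{j+1}=Q_j^{1.01}$. Let $e_j=(1,0)$ for even $j$ and $e_j=(0,1)$ for odd $j$.

\begin{lemma}\label{lemma:chain}
Let $(\epsilon_j)_{j\geq2}$ be non-increasing, with $Q_j^{-a}\leq\epsilon_j\leq1/2$. There are $X=(1,\alpha,c)$ of bounded type and $m_j\in\Z^4$ such that, for $j\geq2$:
\begin{enumerate}
\item $\omega(m_{j-1},m_j)=0$, and $m_{j-1},m_j$ generate a primitive sublattice of rank two;
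\item $Q_j\leq q(m_j)\leq2Q_j$ and $|w(m_j)-\epsilon_je_j|\leq\epsilon_j/10$;
\item $|y(m_j)|\leq C\epsilon_j\epsilon_{j+1}/Q_{j+1}$.
\end{enumerate}
In particular
\begin{equation}\label{eq:relay}
\sys(T)\leq C\epsilon_j\qquad\text{for }Q_j/\epsilon_j\leq T\leq Q_{j+1}/\epsilon_{j+1}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: avoiding strips.} We use the device behind the hyperplane potential game of \cite{FSU}. Fix an integer $N$ with $10N^{-0.1}\leq1/2$ and put $\delta=N^{-0.9}/2$. The point $\alpha$ will be the intersection of nested closed squares $\Sigma_n$ with centers $\alpha_n$ and sides $\rho_n=\rho_0N^{-n}$. At stage $n$, knowing $\Sigma_n$, we announce some strips in the plane, whose \emph{cost} $\sum(\text{width}/\rho_n)^{0.9}$ must be at most $\delta$.

We choose the squares so that the same sum, taken over the strips which were announced before stage $n$ and meet $\Sigma_n$, is at most $\delta$. Suppose that this holds at stage $n$. With the new strips the sum is at most $N^{-0.9}$. Each strip counted then has width at most $\rho_{n+1}$, and meets at most $10N$ of the $N^2$ subsquares. The average over subsquares of the sum for stage $n+1$ is at most $10N^{-0.1}\cdot2\delta\leq\delta$, so $\Sigma_{n+1}$ can be chosen. Since $\delta<1$,
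\begin{equation}\label{eq:avoid}
\Sigma_n\text{ misses every strip of width at least $\rho_n$ announced before stage }n.
\end{equation}
We shall announce three families of strips, each of cost at most $\delta/3$ per stage.

\smallskip
\emph{Step 2: the vectors $m_j$.} Start with $m_0=(1,(0,0),0)$ and $m_1=(Q_1,(\lfloor Q_1/2\rfloor,1),0)$. Let $\rho_0=Q_1^{-1.001}$ and let $\alpha_0$ be the point where $w(m_1)=(0,1/2)$. There $w(m_0)$ is close to $(-1/2,0)$. The vector $m_j$ is chosen at the first stage with $\rho_n\leq Q_j^{-1.001}$, in such a way that (1) holds and (2) holds on all of $\Sigma_n$.

Suppose $m_j$ has been chosen, and write $Q=Q_j$, $Q'=Q_{j+1}$, $H=Q^{3a}$. On the current square $w(m_{j-1})$ and $w(m_j)$ have length at most $1$, and their determinant is at least $Q^{-2a}/2$ in absolute value. Let $m_j^\perp$ be the symplectic orthogonal of $m_j$ and $\Lambda=m_j^\perp\cap\Z^4$. For each $\alpha$, the functions $(q,w)$ are coordinates on $m_j^\perp$. A linear form on $m_j^\perp$ can thus be written as
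$$\ell=\eta(\alpha)\,q+\xi\cdot w,\qquad\eta(\alpha)=\eta(0)+\xi\cdot\alpha .$$
Call $\ell$ \emph{small at $\alpha$} if it is non-zero, is integer valued on $\Lambda$, and satisfies $|\xi|\leq H$ and $|\eta(\alpha)|\leq H/Q'$.

Consider the first stage with $\rho_n\leq Q^{-1.005}$. A form which is small at some point of $\Sigma_n$ has $|\eta|\leq CHQ^{-1.005}$ on all of $\Sigma_n$. By (1), an integer form vanishing on $m_{j-1}$ and $m_j$ is an integer multiple of $\omega(m_{j-1},\cdot)$. For the latter form, \eqref{eq:omega} gives
$$|\eta|=|\det(w(m_{j-1}),w(m_j))|/q(m_j)\geq Q^{-1-2a}/4,$$
which is much larger. Hence a form which is small somewhere on $\Sigma_n$ is determined by the integers $\ell(m_{j-1})$, $\ell(m_j)$, and they are not both zero. They are bounded by $|\xi|+1/2$. So there are at most $CH^2$ such forms, and each has $|\xi|\geq1/2$. For each of them we announce the strip $|\eta|\leq H/Q'$, whose width is between $2/Q'$ and $4H/Q'$. The cost is at most $CH^2(HQ^{-0.005})^{0.9}\leq\delta/3$.

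When the time comes to choose $m_{j+1}$, no form is small at $\alpha_n$, by \eqref{eq:avoid}. By Mahler's transference theorem for dual lattices (see \cite{Sch}), $\Lambda$ has a basis $b_1,b_2,b_3$ with $|q(b_i)|\leq CQ'/H$ and $|w(b_i)|\leq C/H$ at $\alpha_n$. Put $L=\lfloor Q^a\rfloor$. For a suitable $b_0\in\Lambda$, all the vectors
$$b_0+n_1b_1+n_2b_2+n_3b_3,\qquad1\leq n_i\leq L,$$
satisfy (2), with index $j+1$, on all of $\Sigma_n$. For (1) we need one whose image in $\Lambda/\Z m_j\cong\Z^2$ is divisible by no prime.

A prime $P\leq L$ excludes a proportion at most $(1+P/L)^3P^{-2}$ of the triples. For larger primes, note that $\omega$ induces the determinant on $\Lambda/\Z m_j$, and that its values on the vectors above are at most $Q^3$. We may assume $\omega(b_1,b_2)\neq0$. There are $O(\log Q)$ primes $P>L$ dividing $\omega(b_1,b_2)$, and each excludes a proportion at most $1/L$. For all but a proportion $1/L$ of the pairs $(n_2,n_3)$, the integer $\omega(b_1,b_0+n_2b_2+n_3b_3)$ is non-zero. For such a pair only its $O(\log Q)$ prime factors matter, and each one not yet considered excludes at most one $n_1$. The total proportion excluded is at most $\sum_PP^{-2}+O(L^{-1}\log Q)<1$. So $m_{j+1}$ exists.

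\smallskip
\emph{Step 3: the last coordinate.} At stage $n$ define $X_n=(1,\alpha_n,c_n)$ by $\omega(X_n,m_j)=0$, where $m_j$ is the last vector chosen. Let $M_i=m_i/q(m_i)=(1,\beta_i,\cdot)$. For any vectors $U=(1,\beta,\cdot)$, $U'=(1,\beta',\cdot)$, $U''=(1,\beta'',\cdot)$ we have
\begin{equation}\label{eq:area}
\omega(U,U'')=\omega(U,U')+\omega(U',U'')+\det(\beta-\beta',\beta''-\beta').
\end{equation}
For $n'\geq n$, consecutive terms of $X_n,M_j,M_{j+1},\dots,M_{j'},X_{n'}$ are $\omega$-orthogonal, where $m_{j'}$ is the last vector chosen by stage $n'$. Their middle coordinates form a polygonal line of length at most $C/Q_j$. Since $\rho_n\geq Q_j^{-1.02}$, we get
\begin{equation}\label{eq:flat}
|\omega(X_n,X_{n'})|\leq CQ_j^{-2}\leq\rho_n^{1.9}.
\end{equation}
It follows that $X_n$ and $M_j$ converge to the same vector $X=(1,\alpha,c)$. By \eqref{eq:area}, $|\omega(M_j,X)|\leq\sum_{i\geq j}|\beta_i-\alpha||\beta_{i+1}-\alpha|$, which with (2) gives (3).

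Let $w_n,y_n$ be the coordinates attached to $X_n$. A direct computation gives
\begin{equation}\label{eq:ychange}
y_{n'}(l)=y_n(l)+\det(\alpha_{n'}-\alpha_n,w_n(l))-q(l)\,\omega(X_n,X_{n'}).
\end{equation}

\emph{Step 4: rational points near $\alpha$.} Three non-collinear rational points with denominators at most $q$ span a triangle of area at least $1/(2q^3)$. So the rational points $p/q$ in the tripled square $3\Sigma_n$ with $q\leq\rho_n^{-2/3}/10$ are collinear; this is the classical simplex lemma. At each stage we announce a strip of width $(\delta/3)^2\rho_n$ centered on their line. By \eqref{eq:avoid} there is $\theta\in(0,1)$, depending only on $Q_1$, such that for $q\neq0$
\begin{equation}\label{eq:alphabad}
|p-q\alpha_n|\geq\theta|q|^{-1/2}\qquad\text{whenever }\rho_n\leq\theta|q|^{-3/2}.
\end{equation}

\emph{Step 5: bounded type.} We choose a large constant $A_0$, and then a very small $\gamma>0$. A \emph{class} is a pair $(Q,B)$ of powers of $2$ with $Q\geq1$ and $\theta Q^{-1/2}\leq B\leq Q$. Put
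$$d=\gamma Q^{-3}/B,\qquad A=A_0(Q/B)^{1/20}.$$
The class is treated at the first stage $n$ with $\rho_n\leq A^4d/16$. We have $A^4d\leq\gamma A_0^4\theta^{-1.2}Q^{-2.2}$. So for small $\gamma$ this stage is not the initial one, and
\begin{equation}\label{eq:legal}
Q\rho_n\leq B/4,\qquad Q\rho_n^{1.9}\leq Bd,\qquad\rho_n\leq\theta Q^{-3/2},\qquad A^3Bd<1.
\end{equation}
For each $l\in\Z^4$ with $|q(l)|\leq Q$, $B/4\leq|w_n(l)|\leq2B$ and $|y_n(l)|\leq A^4Bd$, we announce the strip
$$\{\beta:\ |y_n(l)+\det(\beta-\alpha_n,w_n(l))|\leq2Bd\},$$
whose width is between $2d$ and $16d$. By \eqref{eq:avoid}, \eqref{eq:flat}, \eqref{eq:ychange} and \eqref{eq:legal}, at any stage $n'$ with $\rho_{n'}\leq d$ we then have
\begin{equation}\label{eq:class}
|q(l)|\leq Q,\quad B/2<|w_{n'}(l)|\leq B\quad\Longrightarrow\quad|y_{n'}(l)|>\gamma Q^{-3}.
\end{equation}
Indeed, if $l$ violated this, its strip would have been announced and would contain $\alpha_{n'}$.

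It remains to bound the cost at stage $n$. By induction we may use \eqref{eq:class} for the classes treated earlier. We claim that the convex body
$$K=\{|q|\leq Q/A,\ |w_n|\leq B/A,\ |y_n|\leq A^3Bd/8\}$$
contains no non-zero integer vector $l$. Such a vector has $|y_n(l)|<1$, so $\max(|q(l)|,|w_n(l)|)\geq1$. Round this maximum and $|w_n(l)|$ up to powers of two, $Q'$ and $B'$. By \eqref{eq:alphabad} and \eqref{eq:legal}, $(Q',B')$ is a class. Since $Q'\leq2Q/A$ and $B'\leq2B/A$, it has $d'\geq A^4d/16\geq\rho_n$. As $A_0$ is large, it was treated earlier. Now \eqref{eq:class} gives $|y_n(l)|>\gamma Q'^{-3}\geq A^3Bd/8$, a contradiction.

The vectors whose strips we announce lie in $8AK$. This body has volume at most $C\gamma A^4(B/Q)^2\leq C\gamma A_0^4$, so for small $\gamma$ its integer points lie in a hyperplane. By the claim and a packing argument in that hyperplane, there are at most $(16A+1)^3$ of them. Since $\rho_n\geq A^4d/(16N)$, the class costs at most $CA^3A^{-3.6}$. For each value of $Q/B$, a bounded number of classes is treated at a given stage. The total cost is therefore at most $CA_0^{-0.6}\leq\delta/3$.

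Finally, let $l\neq0$ satisfy $|y(l)|<1$. Letting $n'\to\infty$ in \eqref{eq:alphabad} and \eqref{eq:class} gives $|y(l)|\geq\gamma(C|l|)^{-3}$. Thus $X$ is of bounded type.
\end{proof}

\section{Nilflows of higher step. Proof of Theorem \ref{mainthm1}}\label{sec:higher}

Take $\epsilon_j=Q_j^{-a}$ in Lemma~\ref{lemma:chain}. By \eqref{eq:relay} the resulting nilflow of bounded type collapses. Corollary~\ref{cor:collapse}, together with Fourier series on $H_0$, proves the first assertion of Theorem~\ref{mainthm1}.

For higher step we keep $X$ close, at every scale, to a rational abelian ideal. Two families of ideals are used alternately, much as two frequencies alternate in a construction of Yoccoz \cite{Yo}. Let
$$\mathcal A=\bigoplus_{i=1}^k\Lambda^i\R^k\otimes\Lambda^i\R^k,\qquad\fg=\mathfrak{sl}_2(\R)\otimes\mathcal A.$$
With the exterior product in each factor, $\mathcal A$ is a commutative associative algebra generated in degree one. With the bracket $[l\otimes b,l'\otimes b']=[l,l']\otimes bb'$, the Lie algebra $\fg$ is nilpotent of step $k$. The term $\fg_i$ of its lower central series consists of the degrees at least $i$. The structure constants are integers, and we fix a lattice $\Gamma$ for this rational structure. For $u\in\R^k$, the subspace
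$$\mathfrak{sl}_2(\R)\otimes\bigoplus_i(u\wedge\Lambda^{i-1}\R^k)\otimes\Lambda^i\R^k$$
is an abelian ideal, and so is the analogous subspace formed with the last factor. Put $D=\dim\fg$.

\begin{lemma}\label{lemma:ideals}
There is a Diophantine $X\in\fg$ with the following property. For every large $T$ there is an abelian ideal $\fa$, spanned by elements of $\log\Gamma$ of norm at most $CT^{1/(4D)}$, and there is $X'\in\fa$ with $|X-X'|\leq CT^{-k-2}$.
\end{lemma}

\begin{proof}
Let $L=8D(k+2)$ and $X=l\otimes u\otimes v$, where all coordinates of $l,u,v$ are independent random numbers in $[1,2]$. Those of $l$ are uniform. Those of $u$ have independent fair binary digits at the places $L^j<n\leq2L^j$ with $j$ even, and zeros at the other places. Those of $v$ are defined in the same way with $j$ odd.

Suppose $8DL^j\leq\log_2T\leq8DL^{j+1}$. Truncate $u$ or $v$, according to the parity of $j$, after the place $2L^j$. This gives a rational vector with denominator at most $T^{1/(4D)}$, and an error at most $2^{-L^{j+2}}\leq T^{-k-2}$. The ideal of the truncated vector has the required properties.

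There is $c>0$ such that each coordinate lies in any interval of length $\epsilon$ with probability at most $C\epsilon^c$. Conditioning successively, a non-zero integer trilinear form in $(l,u,v)$ is smaller than $\epsilon^3$ in absolute value with probability at most $3C\epsilon^c$. By the Borel--Cantelli lemma, $X$ is almost surely Diophantine.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{mainthm1}]
Take $X$ as in the lemma. A smooth function of zero average is the sum of a function on the toral factor and of functions $f$ on the quotients by $\exp\fg_{i+1}$, $2\leq i\leq k$, with zero average along $\exp\fg_i$. We treat one such $f$ and work in that quotient, where $\fg_i$ is central. We replace $\fa$ by the sum of its image and $\fg_i$. This is an abelian ideal with the same properties.

For $|t|\leq2T$ the flows of $X$ and $X'$ differ by at most $CT^k|X-X'|$. So, up to $O(1/T)$, we can compute $\Delta_Tf$ with the flow of $X'$. Let $g$ range over a bounded fundamental domain. The function $W\mapsto f(\Gamma\exp(W)g)$ on $\fa$ is periodic under the lattice $\fa\cap\log\Gamma$, and its derivatives are bounded independently of $g$ and $T$. Its Fourier coefficients therefore satisfy $|c_\xi(g)|\leq C_r(1+|\xi|)^{-r}$ for all $r$. They vanish unless the restriction $\chi$ of $\xi$ to $\fg_i$ is non-zero. We obtain
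$$\Delta_Tf(\Gamma g)=\sum_\xi c_\xi(g)\int\varphi(t/T)\,e\big(t\,\xi(\Ad_gX')\big)\,dt+O(1/T).$$
For $R\geq1$ the dual lattice has at most $CT^{1/4}R^D$ points of norm at most $R$. Hence, for any fixed small $\epsilon>0$, the terms with $|\xi|>T^\epsilon$ contribute $O(1/T)$. So do the terms with $|\xi(\Ad_gX')|\geq T^{-1/2}$.

Let $|\xi|\leq T^\epsilon$ and $\chi\neq0$. For some $Y$ in a fixed rational basis of $\fg_{i-1}$, the form $\chi([Y,\cdot])$ on $\fg/\fg_2$ is non-zero. It has bounded denominator and norm $O(T^\epsilon)$. Since $X$ is Diophantine, $|\chi([Y,X'])|\geq T^{-C\epsilon}$ for large $T$. Replacing $g$ by $\exp(sY)g$ adds $s\chi([Y,X'])$ to $\xi(\Ad_gX')$. Thus the set where $|\xi(\Ad_gX')|<T^{-1/2}$ has measure $O(T^{-1/2+C\epsilon})$.

Summing over $\xi$, we find that $\Delta_Tf=O(1/T)$ outside a set of measure $O(T^{-1/8})$, if $\epsilon$ is small. So $\sum_j\Delta_{2^j}f$ converges almost everywhere, and $f$ is a measurable coboundary.
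\end{proof}

\section{Lower bounds for ergodic integrals}\label{sec:lower}

From now on $\phi$ is again an ergodic Heisenberg nilflow. A function which oscillates at scale $1/R$ is affected only by the short vectors with $|w|\leq1/R$. We say that $T$ is \emph{$R$-free} if no non-zero $m\in\Z^{2g}$ satisfies
$$|q(m)|\leq T/4,\qquad|w(m)|\leq1/R,\qquad|y(m)|\leq1/(4T).$$

\begin{lemma}\label{lemma:flat}
There are $c,C>0$ with the following property. If $R$ is large and $T\geq1$ is $R$-free, then there is $f\in H_1$ with $T^{1/2}f\in\cG(R^C)$ such that
$$\|S_Tf\|_2\leq C,\qquad\mu(|S_Tf|\geq c)\geq c.$$
\end{lemma}

\begin{proof}
Rescale a fixed Gevrey bump function to obtain $\kappa\geq0$ on $\R^{2g}$, supported in $|v|\leq c_0/R$, with $\|\kappa\|_2=1$ and with derivatives of order $r$ of $L^2$ norm at most $(CRr^2)^r$. Here $c_0$ is a small constant. Let $(E_i)$ be an orthonormal basis of $H_1$ and $(\xi_i)$ independent standard complex Gaussian variables. Consider the random function
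$$F(x)=\sum_i\xi_i\int\kappa(v)E_i(x\exp v)\,dv.$$
Its variance at each point is $\|\kappa\|_2^2$. Differentiation along $W\in\R^{2g}$ replaces $\kappa$ by $-\partial_W\kappa+\pi i\,\omega(W,\cdot)\kappa$, and $Z$ acts by $2\pi i$. So derivatives of $F$ of order $r$ have variance at most $(CRr^2)^{2r}$. By the Sobolev and Markov inequalities, $F\in\cG(R^C)$ with probability at least $1-1/R$.

The integral $S_TF$ is given by the same formula with the kernel
$$\kappa_T(v)=\int_0^T\kappa(v-tX)\,e(ty(v)/2)\,dt.$$
Its variance $V(x)=\E|S_TF(x)|^2$ is the squared norm of the functional $E\mapsto\int\kappa_T(v)E(x\exp v)\,dv$ on $H_1$. We have $E(x\exp(v+m))=e(\psi_m(x)+\frac12\omega(v,m))E(x\exp v)$. Folding the integral onto $\R^{2g}/\Z^{2g}$ therefore gives the Fourier series
$$V=\sum_mV_m\,e(\psi_m),\qquad V_m=\int\kappa_T(v+m)\overline{\kappa_T(v)}\,e(\tfrac12\omega(v,m))\,dv.$$
Write out the two factors with time variables $s+t$ and $s$, and replace $v$ by $v+sX$. The amplitude becomes $\kappa(v+m-tX)\kappa(v)$, and the phase becomes $sy(m)$ plus terms independent of $s$. Integrating first in $s$, we get
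$$|V_m|\leq\frac CR\min\big(T,|y(m)|^{-1}\big).$$
Moreover $V_m=0$ unless $|q(m)|\leq2T$ and $|w(m)|\leq1/(2R)$. For $m=0$ the phase is close to zero, so $V_0\geq cT/R$.

Since $T$ is $R$-free, the points $(q(m)/T,Ty(m))$ with $V_m\neq0$ are $1/4$-separated. Hence $\int V^2d\mu=\sum|V_m|^2\leq C(T/R)^2$. For $f=(R/T)^{1/2}F$ it follows that
$$c\leq\E\int|S_Tf|^2d\mu\leq C,\qquad\E\int|S_Tf|^4d\mu\leq C.$$
By the Paley--Zygmund inequality, $\mu(|S_Tf|\geq c)\geq c$ with probability at least $c$, for a smaller $c$. By Markov's inequality some such realization has the other two properties.
\end{proof}

\begin{lemma}\label{lemma:free}
If $\phi$ does not collapse, there are $T_n\to\infty$ and $R_n=T_n^{o(1)}\to\infty$ such that $T_n$ is $R_n$-free.
\end{lemma}

\begin{proof}
Along a sequence $T\to\infty$ we have $\sys(T)\geq\epsilon$, with $\epsilon=T^{-o(1)}\to0$. Put $R=\epsilon^{-10}$ and $I=\lceil2\log_2(1/\epsilon)\rceil$. Suppose that none of the times $2^iT$, $|i|\leq I$, is $R$-free, and let $m_i$ be the corresponding vectors. The plane vectors $b_i=(q(m_i)/T,Ty(m_i))$ have length at least $\epsilon$, and $|\det(b_i,b_{i+1})|<1/2$. By \eqref{eq:omega} this determinant is within $O(R^{-2})$ of an integer, so it is $O(R^{-2})$. Thus the lines spanned by $b_i$ and $b_{i+1}$ make an angle $O(\epsilon^{18})$. But $b_{-I}$ is within an angle $O(\epsilon)$ of the second axis, and $b_I$ of the first. This is a contradiction.
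\end{proof}

\begin{lemma}\label{lemma:baire}
Let $\mathcal E$ be a closed subspace of $C^\infty(M)$. Suppose that $f_n\to0$ in $\mathcal E$ and $\mu(|S_{T_n}f_n|\geq c)\geq c>0$. Then the generic element of $\mathcal E$ is not a measurable coboundary.
\end{lemma}

\begin{proof}
Every measurable coboundary lies in one of the closed sets
$$\{f:\ \mu(|S_Tf|>K)\leq c/3\text{ for all }T\},\qquad K=1,2,\dots$$
If $f$ belongs to such a set then $f+(3K/c)f_n$ does not, so its interior is empty.
\end{proof}

\section{Stretching of central circles. Proof of Theorem \ref{mainthm2}}\label{sec:stretch}

The next lemma is an instance of the dichotomy of \cite{AFU} and \cite{AFRU}. For a single central character their argument is short, and we include it.

\begin{lemma}\label{lemma:mixing}
Let $\tau=1+\re f\in\cT_1$. If $f$ is not a measurable coboundary, then $h=h^\tau$ is mixing.
\end{lemma}

\begin{proof}
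First, for every $K$,
\begin{equation}\label{eq:cesaro}
\frac1L\int_{-L}^L\mu(|S_sf|\leq K)\,ds\to0\qquad\text{as }L\to\infty.
\end{equation}
Otherwise the mean ergodic theorem gives a non-zero invariant $L^2$ function for the flow $(x,\zeta)\mapsto(\phi_sx,\zeta+S_sf(x))$ on $M\times\C$, hence an invariant set of finite positive measure. By ergodicity almost all its fibers have finite positive area. Their coordinatewise lowest medians form a transfer function for $f$.

Next, $|S_Tf|\to\infty$ in measure. Suppose instead that the sets $A_n=\{|S_{T_n}f|\leq K\}$ have measure at least $\delta>0$, with $T_n\to\infty$. By the Cauchy--Schwarz inequality, $\frac1L\int_{-L}^L\mu(A_n\cap\phi_{-s}A_n)\,ds\geq\delta^2$. On $A_n\cap\phi_{-s}A_n$ we have $|S_sf\circ\phi_{T_n}-S_sf|\leq2K$. Since $\phi$ is mixing on $H_0^\perp$, every limit law of $(S_sf,S_sf\circ\phi_{T_n})$ is invariant under rotations of the second coordinate. Hence
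$$\limsup_n\mu(A_n\cap\phi_{-s}A_n)\leq\int\min(1,CK/|S_sf|)\,d\mu.$$
By Fatou's lemma this contradicts \eqref{eq:cesaro}.

Now write $h_t(x)=\phi_{s(x)}(x)$ and $D(x)=S_{s(x)}f(x)$. Then $t=s+\re D$, so $|S_tf|\leq2|D|$, and $|D|\to\infty$ in measure as $t\to\infty$. Let a prime denote the derivative along the circle $x_z=x\exp(zZ)$. We have
$$D'=2\pi iD+s'\,f\circ h_t,\qquad s'\,\tau\circ h_t=2\pi\im D.$$
Thus $|D'|\leq C|D|$, and $|D|$ is comparable to $A=|D(x)|$ on the whole circle. The argument $\vartheta$ of $D$ satisfies $\vartheta'=2\pi+O(|\sin\vartheta|)$. So the part of the circle where $|\sin\vartheta|\leq\epsilon$ has measure $O(\epsilon)$.

Let $F_1,F_2$ be smooth and $F=XF_1/\tau$. Then
$$2\pi(\im D)\,F\circ h_t=(F_1\circ h_t)'-(ZF_1)\circ h_t.$$
Cut off smoothly the region $|\sin\vartheta|\leq\epsilon$, and integrate by parts on the rest of the circle. This gives
$$\Big|\int_0^1F(h_tx_z)\,(F_2\tau)(x_z)\,dz\Big|\leq C(\epsilon+\epsilon^{-2}A^{-1}).$$
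The left side is bounded, so integration in $x$ shows that $\int(F\circ h_t)F_2\,\tau\,d\mu\to0$. By ergodicity the functions $F$ are dense among the functions of zero average in $L^2(\tau\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm2}]
Part (a) is Corollary~\ref{cor:collapse}. If $\phi$ does not collapse, Lemmas~\ref{lemma:free} and~\ref{lemma:flat} give functions $f_n\in H_1$ with $\|f_n\|_{C^r}\leq T_n^{-1/2+o(1)}$ for each $r$, to which Lemma~\ref{lemma:baire} applies. Part (b) then follows from Lemma~\ref{lemma:mixing}.

For (c) it remains to treat a flow which is not Diophantine. There are then integer forms $\ell_n$ such that the toral functions $f_n=X\,e(\ell_n)$ tend to $0$ in $C^\infty$. For suitable $T_n$ we have $|S_{T_n}f_n|=2$. By Lemma~\ref{lemma:baire}, some smooth function of zero average is not a measurable coboundary. A small multiple of its real or imaginary part gives a non-trivial time-change.
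\end{proof}

\section{Limit distribution of transfer functions}\label{sec:limit}

We now define the nilflow of Theorem~\ref{mainthm3}. Put $\epsilon_2=Q_2^{-a}$ and
$$\epsilon_{j+1}=\begin{cases}\epsilon_j&\text{if }\epsilon_j\leq\exp(-\sqrt{\log Q_{j+1}}),\\ Q_{j+1}^{-a}&\text{otherwise.}\end{cases}$$
The second case occurs infinitely often, and we then call $j$ a \emph{drop}. Let $X$ be given by Lemma~\ref{lemma:chain}. We always have $\epsilon_j\leq\exp(-\sqrt{\log Q_j})$, so \eqref{eq:relay} gives
\begin{equation}\label{eq:slow}
\sys(T)\leq\exp(-\tfrac12\sqrt{\log T})\qquad\text{for large }T.
\end{equation}
By Corollary~\ref{cor:gevrey} and the Borel--Cantelli lemma, every function of zero average in any class $\cG(B)$ is a measurable coboundary. This proves Theorem~\ref{mainthm3}(a). It also shows that the measurably trivial time-changes are dense in $\cT$ and in $\cT_1$.

\begin{lemma}\label{lemma:kick}
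There are smooth functions $f_n\in H_1$ tending to $0$ in $C^\infty$, with measurable transfer functions $v_n$ satisfying $v_n(x\exp zZ)=e(z)v_n(x)$, and there is a complex random variable $v$, such that:
\begin{enumerate}
\item the law of $(x,v_n(x))$ under $\mu$ converges to the product of $\mu$ and the law of $v$;
\item the law of $v$ is rotation invariant and is not concentrated at $0$;
\item $\mathbb P(|v|>s)\leq C/s$ for all $s>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $j$ tend to infinity through the drops. Put $m=m_{j+1}$, $q=q(m)$ and $R=10/\epsilon_j$. Then
\begin{equation}\label{eq:drop}
R=q^{o(1)},\qquad|w(m)|\leq Cq^{-a},\qquad|y(m)|\leq Cq^{-1.01}.
\end{equation}

We first check that $q$ is $R$-free. Let $m'$ satisfy the three inequalities in the definition. By \eqref{eq:omega} and Lemma~\ref{lemma:chain}, the integers $\omega(m,m')$ and $\omega(m_j,m')$ have absolute value less than $1$, so they vanish. By part (1) of that lemma, $m'=km_j+k'm$ with $k,k'\in\Z$. By part (2), $|w(m')|\geq|k|\epsilon_j/2$, so $k=0$. Then $|q(m')|\leq q/4$ forces $k'=0$.

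Let $f$ be given by Lemma~\ref{lemma:flat} with $T=q$. For each $r$ we have $\|f\|_{C^r}\leq q^{-1/2+o(1)}$. Let $U=\lim_iu_{2^i}f$ be its transfer function. We claim that
\begin{equation}\label{eq:pole}
(e(\psi_m)-1)U-S_qf\to0\quad\text{in measure.}
\end{equation}

Let $T_0$ be a power of two comparable to $q^{1+a/2}$. For $T\geq T_0$ we have $\sys(T)\leq Cq^{-a/2}$: use $m$ up to the time $Q_{j+1}/\epsilon_{j+1}$, and \eqref{eq:relay} afterwards. Apply Corollary~\ref{cor:gevrey} with $B=R^C$ and with $\epsilon$ the minimum of this bound and the bound in \eqref{eq:slow}. The measures of the exceptional sets, summed over dyadic $T\geq T_0$, tend to zero. So $U-U_0\to0$ in measure, where $U_0=u_{T_0}f$.

Write $m=qX+W$ and $y=y(m)$, so that $\exp m=\exp(qX)\exp(W-\frac12qyZ)$. Recall that $W(f\circ\phi_t)=(Wf-tyZf)\circ\phi_t$. From \eqref{eq:hol}, \eqref{eq:L2} and \eqref{eq:drop} we obtain
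$$\|e(\psi_m)U_0-U_0\circ\phi_q\|_2\leq C(|W|+T_0|y|)\,T_0^{1/2}\|f\|_{C^5}\leq q^{-3a/4+o(1)}.$$
From \eqref{eq:Xu} and \eqref{eq:L2},
$$\|U_0\circ\phi_q-U_0-S_qf\|_2\leq q\|XU_0-f\|_2\leq Cq\,T_0^{-1/2}\|f\|_{C^4}\leq q^{-a/4+o(1)}.$$
This proves \eqref{eq:pole}.

Consider the image under $\psi_m$ of the measure $|S_qf|^2\mu$. By \eqref{eq:hol}, its Fourier coefficients are $\langle S_qf(\cdot\exp km),S_qf\rangle$. They are bounded, and for $|k|\geq2$ they are $O(q^2|kq|^{-4})$ by \eqref{eq:decay}. So this image has bounded density. Since $\psi_m$ is uniformly distributed, Chebyshev's inequality conditioned on $\psi_m$ gives
$$\mu\big(|S_qf|>s|e(\psi_m)-1|\big)\leq\int_{-1/2}^{1/2}\min\Big(1,\frac C{s^2z^2}\Big)dz\leq\frac{C'}s.$$

By \eqref{eq:pole}, the laws of the functions $U$ are tight, and every limit satisfies (3). Since $\mu(|S_qf|\geq c)\geq c$, no limit is concentrated at $0$. Pass to a convergent subsequence $(f_n,v_n)$ of the pairs $(f,U)$. Equivariance and rotation invariance are inherited from $f\in H_1$.

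For (1) we use the argument of Eagleson's theorem \cite{Ea}. For each $t$, $v_n\circ\phi_t-v_n=S_tf_n\to0$. So any limit law of $(x,v_n(x))$ is invariant under $\phi_t\times\mathrm{id}$. By unique ergodicity it is a product.
\end{proof}

\section{Spectral measures. Proof of Theorem \ref{mainthm3}}\label{sec:spec}

In this section ``trivial'' means measurably trivial. The argument takes place either in $\cT$ or in $\cT_1$; both are stable under the perturbations we use. Fix a continuous function $F$, and let $\sigma^\tau$ be its spectral measure for $h^\tau$. It depends continuously on $\tau$ in the weak topology.

Let $\tau$ be trivial, with transfer function $u$, and write $x_z=x\exp(zZ)$. Under \eqref{eq:conj}, the central circle action corresponds to
$$\zeta_z(x)=h^\tau_{u(x)-u(x_z)}(x_z).$$
This action preserves $\tau\mu$ and commutes with $h^\tau$. So $F$ has a joint spectral measure $\nu^\tau$ on $\R\times\Z$:
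\begin{equation}\label{eq:joint}
\widehat{\nu^\tau}(t,z)=\int e^{i\lambda t}e(kz)\,d\nu^\tau(\lambda,k)=\int F\big(h^\tau_{t+u(x)-u(x_z)}(x_z)\big)\overline{F(x)}\,\tau(x)\,d\mu(x).
\end{equation}
Its first marginal is $\sigma^\tau$. The nilflow has pure point spectrum on $H_0$ and is mixing on $H_0^\perp$. Therefore $\nu^\tau$ is purely atomic on $\R\times\{0\}$, and has no other atoms.

Let $v$ be as in Lemma~\ref{lemma:kick} and let $J_k$ denote the Bessel functions. For $\lambda\in\R$, the numbers $p_\lambda(k)=\E J_k(\lambda|v|)^2$ form a symmetric probability on $\Z$, which depends continuously on $\lambda$. By Neumann's addition formula and rotation invariance, its characteristic function is
$$\chi_\lambda(z)=\E J_0(2\lambda|v|\sin\pi z)=\E\exp\big(i\lambda\re[(1-e(z))v]\big).$$
Let $P$ be the Markov kernel on $\R\times\Z$ which keeps $\lambda$ fixed and adds to $k$ a step of law $p_\lambda$.

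\begin{lemma}\label{lemma:walk}
Let $\tau$ be trivial. Then $\tau_n=\tau+\re f_n$ is trivial, $\tau_n\to\tau$, and $\nu^{\tau_n}\to\nu^\tau P$ weakly.
\end{lemma}

\begin{proof}
The transfer function of $\tau_n-1$ is $u+\re v_n$. So, when $\tau$ is replaced by $\tau_n$, the time in \eqref{eq:joint} increases by $\re[(1-e(z))v_n(x)]$. The flows $h^{\tau_n}$ converge to $h^\tau$ uniformly for bounded times. By Lemma~\ref{lemma:kick}(1), and Lusin's theorem applied to $u(x)-u(x_z)$,
$$\widehat{\nu^{\tau_n}}(t,z)\to\E\,\widehat{\nu^\tau}\big(t+\re[(1-e(z))v],z\big)=\int e^{i\lambda t}e(kz)\chi_\lambda(z)\,d\nu^\tau(\lambda,k).$$
The right side is the Fourier transform of $\nu^\tau P$, and L\'evy's theorem applies.
\end{proof}

\begin{lemma}\label{lemma:rec}
Let $\lambda\neq0$. From any starting point, the random walk with steps $p_\lambda$ almost surely visits $0$. The probability that it is at $0$ at time $N$ tends to zero.
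\end{lemma}

\begin{proof}
Since $v$ is not concentrated at $0$, we have $|\chi_\lambda(z)|<1$ for $z\notin\Z$. So the walk is irreducible, and the second probability is at most $\int_0^1|\chi_\lambda|^Ndz\to0$. By Lemma~\ref{lemma:kick}(3),
$$1-\chi_\lambda(z)\leq C\,\E\min(1,\lambda^2z^2|v|^2)\leq C'|\lambda z|.$$
Hence $\int_0^1dz/(1-\chi_\lambda)=\infty$, which for a symmetric walk is the Chung--Fuchs criterion for recurrence (see \cite{Sp}).
\end{proof}

\begin{lemma}\label{lemma:trap}
Let $\tau$ be trivial and $\epsilon>0$. Arbitrarily close to $\tau$ there is a trivial $\tau'$ such that $\sigma^{\tau'}(\R\setminus O)<\epsilon$ for some open set $O$ of Lebesgue measure $|O|<\epsilon$.
\end{lemma}

\begin{proof}
Let $g_0=1$ and $g_N=\mathbf 1_{k\neq0}\,Pg_{N-1}$. Thus $g_N(\lambda,k)$ is the probability that the walk started at $k$ avoids $0$ at the times $0,\dots,N-1$. It is a continuous function. We prove the following by induction on $N$: for every trivial $\tau$, every continuous $b:\R\to[0,1]$ and every $\epsilon>0$, there are a trivial $\tau'$ arbitrarily close to $\tau$ and an open set $O$ such that
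\begin{equation}\label{eq:induct}
|O|<\epsilon,\qquad\int_{\R\setminus O}b\,d\sigma^{\tau'}<\int b(\lambda)g_N(\lambda,k)\,d\nu^\tau+\epsilon.
\end{equation}

For $N=0$ take $\tau'=\tau$. For $N\geq1$, choose a finite set $E\subset\R$ with $\nu^\tau((\R\setminus E)\times\{0\})<\epsilon/4$, and an open set $O_1\supset E$ with $|O_1|<\epsilon/2$. Let $0\leq b_1\leq b$ be continuous, equal to $0$ on $E$ and to $b$ outside $O_1$. By Lemma~\ref{lemma:walk},
$$\lim_n\int b_1g_{N-1}\,d\nu^{\tau_n}=\int b_1\,Pg_{N-1}\,d\nu^\tau\leq\int b\,g_N\,d\nu^\tau+\epsilon/4.$$
Fix a large $n$, apply the inductive hypothesis to $\tau_n$, $b_1$ and $\epsilon/2$, and add $O_1$ to the resulting open set. This proves \eqref{eq:induct}.

Finally, take $b$ equal to $0$ at the origin and to $1$ outside a short open interval, and add this interval to $O$. By Lemma~\ref{lemma:rec}, $\int b\,g_N\,d\nu^\tau\to0$ as $N\to\infty$.
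\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm3}]
Part (a) was proved in Section~\ref{sec:limit}. The rest follows by category arguments of the kind used by Simon \cite{Si}.

For fixed $F$ and $\epsilon$, consider the set of $\tau$ such that $\sigma^\tau(\R\setminus O)<\epsilon$ for some open $O$ with $|O|<\epsilon$. It is open by weak continuity, and dense by Lemma~\ref{lemma:trap}. Intersect these sets over rational $\epsilon$ and over a countable dense family of continuous functions $F$. We find that the spectrum is purely singular for generic $\tau$, both in $\cT$ and in $\cT_1$.

The flow does not collapse, but for mixing we can argue directly. The functions $f_n$ of Lemma~\ref{lemma:kick} come from Lemma~\ref{lemma:flat}, so Lemma~\ref{lemma:baire} applies to them. By Lemma~\ref{lemma:mixing}, $h^\tau$ is mixing for generic $\tau\in\cT_1$. This proves (c).

For (b), let $\mathcal W(\tau)=\sum_{\lambda\neq0}\sigma^\tau(\{\lambda\})^2$. By ergodicity it is the $\sigma^\tau\times\sigma^\tau$ measure of the diagonal minus $|\int F\tau\,d\mu|^4$. So $\mathcal W$ is upper semicontinuous. For trivial $\tau$,
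$$\mathcal W(\tau)^{1/2}\leq\nu^\tau(\R\times\{0\})-\Big|\int F\tau\,d\mu\Big|^2.$$
By Lemma~\ref{lemma:rec}, $(\nu^\tau P^N)(\R\times\{0\})\to|\int F\tau\,d\mu|^2$. Applying Lemma~\ref{lemma:walk} $N$ times, we see that the open sets $\{\mathcal W<\epsilon\}$ are dense. Hence $h^\tau$ is weakly mixing for generic $\tau$.

For (d), suppose that all correlations of smooth functions of zero average are $O(\varrho(t))$. By the uniform boundedness principle there is an integer $r$ such that, for all smooth $F_1,F_2$ and all $t\geq0$,
$$\Big|\int(F_1\circ h^\tau_t)F_2\,\tau\,d\mu-\int F_1\tau\,d\mu\int F_2\tau\,d\mu\Big|\leq r\varrho(t)\|F_1\|_{C^r}\|F_2\|_{C^r}.$$
For each $r$ this condition defines a closed set of time-changes. It contains no trivial one, so it is nowhere dense.
\end{proof}

\begin{thebibliography}{AFRU}

\bibitem[AFRU]{AFRU} A.~Avila, G.~Forni, D.~Ravotti and C.~Ulcigrai, \emph{Mixing for smooth time-changes of general nilflows}, Adv. Math. 385 (2021); arXiv:1905.11628.

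\bibitem[AFU]{AFU} A.~Avila, G.~Forni and C.~Ulcigrai, \emph{Mixing for time-changes of Heisenberg nilflows}, J. Differential Geom. 89 (2011); arXiv:1003.4636.

\bibitem[CF]{CF} S.~Cosentino and L.~Flaminio, \emph{Equidistribution for higher-rank Abelian actions on Heisenberg nilmanifolds}, J. Mod. Dyn. 9 (2015).

\bibitem[Da]{Da} S.~G.~Dani, \emph{Divergent trajectories of flows on homogeneous spaces and Diophantine approximation}, J. Reine Angew. Math. 359 (1985).

\bibitem[Ea]{Ea} G.~K.~Eagleson, \emph{Some simple conditions for limit theorems to be mixing}, Teor. Veroyatnost. i Primenen. 21 (1976).

\bibitem[Fa]{Fa} B.~Fayad, \emph{Smooth mixing flows with purely singular spectra}, Duke Math. J. 132 (2006).

\bibitem[FFK]{FFK} B.~Fayad, G.~Forni and A.~Kanigowski, \emph{Lebesgue spectrum of countable multiplicity for conservative flows on the torus}, J. Amer. Math. Soc. 34 (2021).

\bibitem[FSU]{FSU} L.~Fishman, D.~Simmons and M.~Urba\'nski, \emph{Diophantine approximation and the geometry of limit sets in Gromov hyperbolic metric spaces}, Mem. Amer. Math. Soc. 254 (2018).

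\bibitem[FF1]{FF1} L.~Flaminio and G.~Forni, \emph{Equidistribution of nilflows and applications to theta sums}, Ergodic Theory Dynam. Systems 26 (2006).

\bibitem[FF2]{FF2} L.~Flaminio and G.~Forni, \emph{On the cohomological equation for nilflows}, J. Mod. Dyn. 1 (2007).

\bibitem[FK]{FK} G.~Forni and A.~Kanigowski, \emph{Time-changes of Heisenberg nilflows}, Ast\'erisque 416 (2020).

\bibitem[FU]{FU} G.~Forni and C.~Ulcigrai, \emph{Time-changes of horocycle flows}, J. Mod. Dyn. 6 (2012).

\bibitem[GT]{GT} B.~Green and T.~Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012).

\bibitem[GM]{GM} J.~Griffin and J.~Marklof, \emph{Limit theorems for skew translations}, J. Mod. Dyn. 8 (2014).

\bibitem[Ka]{Ka} A.~Katok, \emph{Combinatorial constructions in ergodic theory and dynamics}, Univ. Lecture Ser. 30, Amer. Math. Soc., 2003.

\bibitem[Kh]{Kh} A.~Khintchine, \emph{\"Uber eine Klasse linearer diophantischer Approximationen}, Rend. Circ. Mat. Palermo 50 (1926).

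\bibitem[Ra]{Ra} D.~Ravotti, \emph{Mixing for suspension flows over skew-translations and time-changes of quasi-abelian filiform nilflows}, Ergodic Theory Dynam. Systems 39 (2019).

\bibitem[Sch]{Sch} W.~M.~Schmidt, \emph{Diophantine approximation}, Lecture Notes in Math. 785, Springer, 1980.

\bibitem[Si]{Si} B.~Simon, \emph{Operators with singular continuous spectrum: I. General operators}, Ann. of Math. 141 (1995).

\bibitem[Sp]{Sp} F.~Spitzer, \emph{Principles of random walk}, second edition, Springer, 1976.

\bibitem[Yo]{Yo} J.-C.~Yoccoz, \emph{Petits diviseurs en dimension 1}, Ast\'erisque 231 (1995).

\end{thebibliography}
\end{document}
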